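\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\hC}{\widehat{\C}}
\newcommand{\db}{\bar\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Coulomb gases with singular densities]{Free energy expansions of planar Coulomb gases\\ with conical singularities and degenerate densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
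We consider the planar Coulomb gas at $\beta=2$ in a potential whose equilibrium density vanishes or diverges inside the droplet. For finitely many conical singularities of arbitrary real orders, possibly carrying point charges, we expand the free energy up to the $O(1)$ term whenever the droplet is connected and has smooth boundary. No symmetry is assumed. The coefficient of $\log N$ is the topological one plus a local contribution from each singularity. For isotropic singularities this proves a conjecture of Byun for such droplets, and we evaluate their contribution to the constant term by the Barnes double zeta function. Anisotropic singularities produce a further logarithmic term. We show that the singularities make the same contributions for an arbitrary droplet. We also find the anomalous power of $N$ that appears when the density degenerates along a curve. The proof adapts the deformation to rotationally symmetric references of Byun, Seo and Yang, with the scale at which a singularity is regularised as the deformation parameter.
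\end{abstract}

\maketitle

\section{Introduction}

\subsection{Models and singularities}

This paper treats three questions on Coulomb gases with a singular equilibrium density.
\begin{itemize}
\item What are the $\log N$ and $O(1)$ terms of the free energy in the presence of conical singularities?
\item How do moments of the characteristic polynomial grow at such singularities?
\item Which new term appears when the density degenerates along a curve?
\end{itemize}

\subsubsection{Partition function}
Put $dA=d^2z/\pi$, $\Delta=\partial\db$ and $U^\mu(z)=\int\log|z-x|^2\,d\mu(x)$. For a weight $W$, let
\begin{equation}\label{Zn}
Z_n[W]=\int_{\C^n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^nW(z_j)\,dA(z_j)=n!\prod_{j=0}^{n-1}h_j ,
\end{equation}
where $h_j$ is the least squared norm in $L^2(W\,dA)$ of a monic polynomial of degree $j$. We study
$$
Z_N(Q,w):=Z_N[e^{-NQ}w],\qquad w(z)=e^{u(z)}\prod_j|z-a_j|^{2c_j}.
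$$
The potential $Q:\C\to\R\cup\{+\infty\}$ is continuous, is finite somewhere, and satisfies $\liminf_{z\to\infty}Q/\log|z|^2>1$. The points $a_j$ are distinct and finite in number, $c_j>-1$, and $u$ is real, smooth and $O(\log|z|)$ at infinity.

Let $\sigma$ be the probability measure minimising $\iint\log|z-x|^{-1}d\mu\,d\mu+\int Q\,d\mu$, and let $I$ be the minimum. The support $S$ of $\sigma$ is the droplet. For a suitable constant, the obstacle function $V=U^\sigma+\mathrm{const}$ satisfies $V\le Q$, with equality on $S$; see \cite{ST}. In $\Int S$ we have $d\sigma=\rho\,dA$ with $\rho:=\Delta Q$.

\subsubsection{Conical singularities}

\begin{defi}[Conical point]
A point $a_j\in\Int S$ is \emph{conical} if near $a_j$ the distribution $\Delta Q$ is a function of the form
\begin{equation}\label{cone}
\rho(a_j+z)=|z|^{2d_j-2}\,\omega_j(\arg z)\,e^{\mathsf e(z)},\qquad |\nabla^k\mathsf e(z)|\le C_k|z|^{\alpha-k}\quad(k\ge0),
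\end{equation}
where $d_j,\alpha>0$ and $\omega_j$ is smooth and positive on the circle. We call $(d_j,\omega_j,c_j)$ the \emph{tangent cone}. It is \emph{isotropic} if $\omega_j$ is constant.
\end{defi}

An ordinary bulk point carrying a charge has $d_j=1$ and $\omega_j$ constant. A zero of a smooth $\Delta Q$ whose first nonzero Taylor term is positive definite is conical, and it is usually not isotropic.

\begin{defi}[Regular droplet]
The pair $(Q,w)$ has a \emph{regular droplet} if the following hold. The set $S$ is the closure of a connected domain with $C^\infty$ boundary, and $Q>V$ outside $S$. All $a_j$ are conical. Away from the $a_j$, the potential is smooth with $\rho>0$ in a neighbourhood of $S$.
\end{defi}

\subsection{Free energy expansion; predictions for singular densities}

For a smooth positive density, the terms of $\log Z_N$ down to order $N$ follow from the work of Lebl\'e and Serfaty \cite{LS}. Jancovici, Manificat and Pisani \cite{JMP} predicted the next term $\frac{6-\chi}{12}\log N$, where $\chi$ is the Euler characteristic of $S$. Zabrodin and Wiegmann \cite{ZW} predicted the constant term. These predictions have been verified for radial potentials \cite{BKS,ACC} and for particular potentials with point charges \cite{BSY,BYY}; see also \cite{Ro}.

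A conical singularity changes the logarithmic term. This is visible in the exactly solvable potentials $|z|^{2d}$, see \cite{Ch}. It is also visible in quantum Hall states on cones, studied by Can, Chiu, Laskin and Wiegmann \cite{CCLW} and by Klevtsov \cite{Kl17}. Byun \cite{By} obtained the expansion for the lemniscate potentials $|z|^{2d}-t(z^d+\bar z^d)$, with $d$ an integer and a charge at the origin, by reducing it to moments of the Ginibre characteristic polynomial. He conjectured that for a general potential with isotropic singularities, and $w=1$, the coefficient of $\log N$ is
\begin{equation}\label{conj}
\frac{6-\chi}{12}+\sum_j\frac{(d_j-1)^2}{12\,d_j}.
\end{equation}

To our knowledge, planar free energies with $d_j\neq1$ have been expanded to this order only in rotationally symmetric or exactly reducible models; for other singularities of rotationally symmetric models see \cite{No}. Charges at ordinary bulk points were treated in \cite{WW,BDHK}. The local behaviour of the kernel at singular points is known in considerable generality \cite{AS,AKS,CKM,MS}. Finally, Allard and Lahiry \cite{AL} found a term of order $N^{1/4}$ for radial densities vanishing on a circle.

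Our starting point is the method of Byun, Seo and Yang \cite{BSY}. They deform the potential inside one phase until it is rotationally symmetric, expand the derivative of the free energy beyond leading order, and read off the integration constant from a product of gamma functions. We do the same with the length scale at which a singularity is smoothed out. The logarithm is then the accumulated contribution of all scales between $1$ and $N^{-1/(2d)}$.

\section{Main results}

For a tangent cone, define
\begin{equation}\label{gamma}
\gamma(d,\omega,c)=\frac{(d-1)^2}{12d}+\frac{c(c+1-d)}{2d}+\frac1{48d}\int_0^{2\pi}\Big(\frac{\omega'(\theta)}{\omega(\theta)}\Big)^2\frac{d\theta}{2\pi},
\end{equation}
and write $\gamma_j=\gamma(d_j,\omega_j,c_j)$. Throughout, $f:=\log w-\frac12\log\rho$.

\begin{thm}[\textbf{Free energy expansion with conical singularities}]\label{T1}
Suppose that $(Q,w)$ has a regular droplet. Then there is a constant $\mathcal F(Q,w)$ such that, as $N\to\infty$,
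\begin{align*}
\log Z_N(Q,w)&=-IN^2+\frac12N\log N+\Big(\frac{\log(2\pi)}2-1+\int f\,d\sigma\Big)N\\
&\quad+\Big(\frac{6-\chi}{12}+\sum_j\gamma_j\Big)\log N+\mathcal F(Q,w)+o(1).
\end{align*}
In particular, \eqref{conj} holds if all cones are isotropic and $w=1$.
\end{thm}

The next theorem describes the part of the expansion that is due to the singularities. It needs no assumption on the topology or the boundary of $S$. Let $\Omega$ be a relatively compact open subset of $\Int S$. We call $(Q,w)$ \emph{conical on $\Omega$} if the $a_j$ are conical points of $\Omega$ and, apart from them, $Q$ is smooth with $\rho>0$ near $\overline\Omega$. Put
\begin{equation}\label{action}
\fa=\frac12|\partial f|^2-\frac1{24}|\partial\log\rho|^2,\qquad
\LL_\Omega=\lim_{r\to0}\Big(\int_{\Omega\setminus\bigcup\D(a_j,r)}\fa\,dA+\sum_j2d_j\gamma_j\log r\Big).
\end{equation}
The limit exists because, by \eqref{cone}, the mean of $r^2\fa$ over the circle $|z-a_j|=r$ is $d_j\gamma_j+O(r^{\min(\alpha,1)})$.

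\begin{thm}[\textbf{Contribution of the singularities for an arbitrary droplet}]\label{T2}
There is a function $\kappa(d,\omega,c)$ of the tangent cone with the following property. Let $(Q_0,w_0)$ and $(Q_1,w_1)$ be conical on $\Omega$ and equal outside a compact subset of $\Omega$. Then
$$
\log\frac{Z_N(Q_1,w_1)}{Z_N(Q_0,w_0)}=\mathcal T_N(Q_1,w_1)-\mathcal T_N(Q_0,w_0)+o(1),
$$
where
$$
\mathcal T_N=-IN^2+N\int_\Omega f\,d\sigma+\sum_j\gamma_j\log N+\LL_\Omega+\sum_j\kappa(d_j,\omega_j,c_j).
$$
\end{thm}

Let $\zeta_2(s;x)=\sum_{j,k\ge0}(x+j+kd)^{-s}$ be the Barnes double zeta function with periods $1$ and $d$, continued analytically in $s$. A prime denotes the derivative in $s$.

\begin{prop}[\textbf{Evaluation of the constant}]\label{Pk}
For an isotropic cone,
\begin{equation}\label{kappa}
\kappa(d,\omega,c)=\zeta_2'(0;1+c)-\zeta'(-1)+\gamma\log\frac\omega d+\frac{\log d}{12}+\frac{d-1}8-\frac c2 .
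\end{equation}
\end{prop}

\begin{rem}[Nucleation of a hole]
When a hole is about to open in the droplet, $\Delta Q$ generically has a zero with positive definite Hessian $H$. Then $d=2$ and, after a rotation, $\omega$ is proportional to $|1+qe^{2i\theta}|^2$ with $0\le q<1$. The mean of $(\omega'/\omega)^2$ is $8q^2/(1-q^2)$, so for $c=0$
$$
\gamma=\frac{\operatorname{tr}H}{48\sqrt{\det H}}\ \ge\ \frac1{24}.
$$
Thus the order of vanishing does not determine the coefficient of $\log N$. The value \eqref{conj} is a lower bound, attained exactly when all cones are isotropic.
\end{rem}

\begin{rem}[Moments of the characteristic polynomial]
Apply Theorem~\ref{T1} with $u=0$, with and without the charges. For the gas in the potential $Q$ and some $C>0$, we get
$$
\mathbb E\prod_j\prod_{k=1}^N|a_j-z_k|^{2c_j}\sim C\prod_je^{Nc_jU^\sigma(a_j)}\,N^{c_j(c_j+1-d_j)/(2d_j)} .
$$
For $d_j=1$ this is the exponent of \cite{WW,BDHK}. When $d=\omega=1$, formula \eqref{kappa} reads $e^{\kappa+c/2}=(2\pi)^{c/2}/G(1+c)$, where $G$ is the Barnes function. This is the constant in \cite{WW}.
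\end{rem}

We turn to singular curves. For $d>1/2$, let $P(x)=|x|^{2d}/(2d(2d-1))$, let $x_\xi$ solve $P'(x_\xi)=\xi$, and put
\begin{equation}\label{bd}
b_d=\frac1{4\pi}\int_\R\Big(\log\int_\R e^{\xi(x-x_\xi)-P(x)+P(x_\xi)}\,dx-\frac12\log\frac{2\pi}{P''(x_\xi)}\Big)\,d\xi .
\end{equation}

\begin{thm}[\textbf{Degeneration along a curve}]\label{T3}
Let $Q$ have a regular droplet, except that the conical points are replaced by a smooth Jordan curve $\Sigma\subset\Int S$. Suppose that near $\Sigma$
$$
\rho(z)=\omega(p)\,|z-p|^{2d-2}e^{\mathsf e(z)},\qquad|\nabla^k\mathsf e(z)|\le C_k|z-p|^{\alpha-k}\quad(k\ge0),
$$
where $p$ is the point of $\Sigma$ nearest to $z$, $d>1/2$, $\alpha>0$, and $\omega$ is smooth and positive. Then
\begin{align*}
\log Z_N(Q,1)&=-IN^2+\frac12N\log N+\Big(\frac{\log(2\pi)}2-1+\int f\,d\sigma\Big)N\\
&\quad+b_d\int_\Sigma\big(4N\omega(p)\big)^{\frac1{2d}}\,|dp|+o\big(N^{\frac1{2d}}\big).
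\end{align*}
\end{thm}

For $d=2$ this extends the $N^{1/4}$ term of \cite{AL} to arbitrary smooth curves.

\begin{rem}[Scope]
For disconnected droplets, Theorem~\ref{T2} shows that \eqref{conj} is equivalent to the prediction of \cite{JMP} for a smoothed potential; we do not prove that prediction there. The constant $\mathcal F(Q,w)$ is determined relative to its value for a smoothed potential, which we do not evaluate. We have no closed form for $\kappa$ at anisotropic cones. Singular points on $\partial S$ are not considered.
\end{rem}

\subsection*{Organisation of the paper}
Section~\ref{S3} explains the strategy and proves Theorems~\ref{T1} and \ref{T2} and Proposition~\ref{Pk}, assuming three ingredients. Two of these concern the one-point function and are proved in Section~\ref{S4}. The third concerns nonsingular potentials and is proved in Section~\ref{S5}. Section~\ref{S6} is a separate part on singular curves.

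\section{Proof of Theorems~\ref{T1} and \ref{T2}}\label{S3}

The proof has three steps.
\begin{itemize}
\item We regularise a singularity at scale $r$. Halving $r$ changes the free energy by the action \eqref{action}, with an error $O((Nr^{2d})^{-1})$. These errors are summable down to the microscopic scale.
\item The last step, at the microscopic scale, tends to a limit that depends only on the tangent cone. It can therefore be evaluated on a rotationally symmetric reference.
\item At $r\asymp1$ the potential is nonsingular. We compare it with a gas on the sphere by filling the complement of the droplet with particles.
\end{itemize}

\subsection{Deformations of partition functions}

The one-point function of \eqref{Zn} is
\begin{equation}\label{ext}
R(z)=\sup\{|p(z)|^2W(z):\deg p<n,\ \|p\|=1\},
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(W\,dA)$. The \emph{segment} between two pairs is $Q_t=(1-t)Q_0+tQ_1$, $w_t=w_0^{1-t}w_1^t$. A dot denotes $d/dt$.

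Let the pairs be as in Theorem~\ref{T2}. Then $V_0+Q_t-Q_0$ is subharmonic, lies below $Q_t$, and equals $Q_t$ on $S$. It is thus the obstacle function $V_t$, and the droplet does not move. Moreover,
\begin{equation}\label{diff}
\frac d{dt}\log Z_N(Q_t,w_t)=\int\Big(-N\dot Q+\frac{\dot w}w\Big)R_t\,dA,\qquad \dot I=\int\dot Q\,d\sigma_t .
\end{equation}
We abbreviate
$$
X_N(Q,w):=\log Z_N(Q,w)+IN^2-N\int_\Omega f\,d\sigma .
$$

Fix a conical point, placed at the origin, with tangent cone $(d,\omega,c)$. Let $\eta$ be a smooth radial cutoff with values in $[0,1]$, equal to $1$ on $\D(0,1/2)$ and supported in $\D(0,1)$. Let $\mathsf k_s(z)=s^{-2}\mathsf k(z/s)$, where $\mathsf k$ is a smooth radial probability density supported in $\D(0,1)$. The function $E_s=U^{\mathsf k_s}-\log|z|^2$ is supported in $\D(0,s)$ and satisfies $E_s(z)=E_1(z/s)$. Near the origin, $E_s*\rho=\mathsf k_s*Q-Q$. For a small $\delta>0$, define
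\begin{equation}\label{reg}
Q^r=Q+\eta(z/r)\,E_{\delta r}*\rho,\qquad w^r=w\cdot(|z|/r)^{-2c\,\eta(z/r)},\qquad\rho^r=\Delta Q^r .
\end{equation}

\begin{lem}[\textbf{Regularisation}]\label{Lreg}
There are $\delta$, depending only on $(d,\omega)$, and $r_*>0$ such that the following holds for $r\le r_*$. The functions $Q^r$ and $\log w^r$ are smooth on $\D(0,8r_*)$, and $\rho^r>0$ there. We have $|Q^r-Q|\le Cr^{2d}$. On $|\zeta|\le8$, the functions $r^{2-2d}\rho^r(r\zeta)$ are bounded in $C^\infty$ and bounded below.

As $r\to0$, the function $r^{-2d}(Q^r-Q)(r\zeta)$ converges uniformly, and $r^{2-2d}\rho^r(r\zeta)$ converges locally in $C^\infty$. Both limits depend only on $(d,\omega)$.
\end{lem}

\begin{proof}
By \eqref{cone}, $r^{2-2d}\rho(r\zeta)$ tends to $|\zeta|^{2d-2}\omega(\arg\zeta)$. The convergence holds in $C^\infty$ on annuli, and in $L^p_{\rm loc}$ for some $p>1$. Since $E_1$ belongs to every $L^q$ with $q<\infty$, this gives the upper bounds and the limits.

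On $|z|<r/2$ we have $\rho^r=\mathsf k_{\delta r}*\rho$, which is at least a constant times $r^{2d-2}$. On $r/4<|z|<r$, the derivatives of order $k\le2$ of $E_{\delta r}*\rho$ are $O(\delta^2r^{2d-k})$. Hence $\rho^r\ge\rho/2$ there if $\delta$ is small.
\end{proof}

\subsection{Fine asymptotic behaviour and proof of the theorems}

We now state the three ingredients. Put $g=\frac16\Delta\log\rho-\frac12\Delta\log w$.

\begin{prop}[\textbf{Mesoscopic scales}]\label{Pmeso}
Let $r\le r'\le\min(2r,r_*)$, and suppose that $\lambda=Nr^{2d}$ exceeds a suitable constant. Uniformly along the segment between $(Q^r,w^r)$ and $(Q^{r'},w^{r'})$, and uniformly on $\D(0,2r)$,
\begin{equation}\label{Rexp}
R=N\rho-\Delta f+N^{-1}\Delta(g/\rho)+O(r^{-2}\lambda^{-2}).
\end{equation}
Here $\rho,f,g$ refer to the pair on the segment. The same holds on $\overline\Omega$, with $r=1$ and $\lambda=N$, along the segment between two pairs as in Theorem~\ref{T2} that have no singular points.
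\end{prop}

\begin{prop}[\textbf{Microscopic scale}]\label{Pmicro}
Fix $L\ge1$ and put $\eps=N^{-1/(2d)}$. Consider the segment from $(Q^{L\eps},w^{L\eps})$ at $t=0$ to $(Q,w)$ at $t=1$. For $0<|\zeta|\le L$ we have $\eps^2R_t(\eps\zeta)\le C_L|\zeta|^{2tc}$. As $N\to\infty$, $\eps^2R_t(\eps\zeta)$ converges to a limit that depends only on $\zeta,t,L$ and the tangent cone.
\end{prop}

\begin{prop}[\textbf{Nonsingular potentials}]\label{Psmooth}
Theorem~\ref{T1} holds if there are no points $a_j$.
\end{prop}

The first proposition integrates as follows.

\begin{lem}[\textbf{One step of the deformation}]\label{Lstep}
For the endpoints of a segment in Proposition~\ref{Pmeso},
$$
X_N(Q_1,w_1)-X_N(Q_0,w_0)=\int(\fa_1-\fa_0)\,dA+O(\lambda^{-1}).
$$
\end{lem}

\begin{proof}
We have $N\dot Q=O(\lambda)$ and $\dot w/w=O(1)$. Both functions have compact support, of area $O(r^2)$. Insert \eqref{Rexp} into \eqref{diff} and integrate by parts, using $\Delta\dot Q=\dot\rho$. The derivative of $\log Z_N$ becomes
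$$
-N^2\int\dot Q\rho\,dA+N\int\Big(\dot\rho f+\rho\frac{\dot w}w\Big)dA-\int\Big(\frac{\dot\rho}\rho\,g+\frac{\dot w}w\Delta f\Big)dA+O(\lambda^{-1}).
$$
The first term is $-N^2\dot I$. Since $\int\dot\rho\,dA=0$, the second is the derivative of $N\int_\Omega f\,d\sigma$. The third is $\int\dot\fa\,dA$, because
$$
\int\dot\fa\,dA=-\int\dot f\Delta f\,dA+\frac1{12}\int\frac{\dot\rho}\rho\Delta\log\rho\,dA,\qquad\dot f=\frac{\dot w}w-\frac{\dot\rho}{2\rho}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We first remove one singular point and leave the others as they are. Fix a large $L$ and put $r=L\eps$. Apply Lemma~\ref{Lstep} to consecutive scales $\min(2^kr,r_*)$. The errors form a geometric series, so
\begin{equation}\label{chain}
X_N(Q^r,w^r)-X_N(Q^{r_*},w^{r_*})=\LL_\Omega(Q^r,w^r)-\LL_\Omega(Q^{r_*},w^{r_*})+O(L^{-2d}).
\end{equation}
The implied constant does not depend on $L$ or $N$.

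The Dirichlet integral is scale invariant. By Lemma~\ref{Lreg}, the integral of $\fa$ over $\D(0,r)$ for the pair $(Q^r,w^r)$ therefore tends to a number $A$ that depends only on the tangent cone. Outside this disc the pair equals $(Q,w)$. By \eqref{action} and the identity $-2d\log r=\log N-2d\log L$,
\begin{equation}\label{logN}
\LL_\Omega(Q^r,w^r)=\LL_\Omega(Q,w)+\gamma\log N-2d\gamma\log L+A+o(1).
\end{equation}

Next we show that
\begin{equation}\label{last}
X_N(Q,w)-X_N(Q^r,w^r)\longrightarrow J_L,
\end{equation}
where $J_L$ depends only on $L$ and the tangent cone. Substitute $z=\eps\zeta$ in each of the three terms of $X_N$.
\begin{itemize}
\item The function $-N\dot Q+\dot w/w$ in \eqref{diff} is supported in $|\zeta|\le L$, converges pointwise, and is $O(1+|\log|\zeta||)$. Since $c>-1$, Proposition~\ref{Pmicro} and dominated convergence give a limit for the difference of the free energies.
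\item The difference of the energy terms is $\frac12N^2\int(Q-Q^r)(\rho+\rho^r)\,dA$. It converges by Lemma~\ref{Lreg}.
\item The functions $f(\eps\zeta)$ and $f^r(\eps\zeta)$ converge after subtraction of a common constant $(2c-d+1)\log\eps+\mathrm{const}$. This constant drops out of $N\int(f\rho-f^r\rho^r)\,dA$, since $\rho$ and $\rho^r$ have the same mass in $\D(0,r)$.
\end{itemize}
All three limits are determined by $L$ and the tangent cone, which proves \eqref{last}.

Now put $\kappa_L=J_L+A-2d\gamma\log L$ and
$$
Y_N=(X_N-\LL_\Omega)(Q,w)-(X_N-\LL_\Omega)(Q^{r_*},w^{r_*})-\gamma\log N .
$$
By \eqref{chain}--\eqref{last}, we have $\limsup_N|Y_N-\kappa_L|\le CL^{-2d}$. The sequence $Y_N$ does not involve $L$. Hence $Y_N$ converges, and its limit is $\kappa:=\lim_{L\to\infty}\kappa_L$. This limit depends only on the tangent cone.

Remove in this way all singular points of both pairs, one at a time. The two resulting pairs are compared by Lemma~\ref{Lstep} with $\lambda=N$. Adding these relations gives the theorem.
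\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Regularising every singular point by \eqref{reg} gives a nonsingular pair with the same regular droplet. Apply Proposition~\ref{Psmooth} to this pair, and then Theorem~\ref{T2}.
\end{proof}

\subsection{Reference partition functions}\label{Sref}

\begin{proof}[Proof of Proposition~\ref{Pk}]
Take $Q_1=\omega|z|^{2d}/d^2$ and $w_1=|z|^{2c}$. Let $(Q_0,w_0)$ be a smooth radial pair that differs from it only in a small disc, with $\rho_0>0$ and with $\rho_0,w_0$ constant near the origin. We compute the constant term of $\sum_{j<N}\log h_j$ for both pairs. The sum is split at $j=\tau_0N$, where $1/\tau_0$ is a large integer dividing $N$.

\emph{Small degrees.} For $(Q_1,w_1)$, put $x=j+1+c$. By Lerch's formula,
$$
h_j=\frac1d\,\Gamma\Big(\frac xd\Big)\Big(\frac{d^2}{N\omega}\Big)^{x/d}=\sqrt{\frac{2\pi}d}\Big(\frac d{N\omega}\Big)^{x/d}e^{\zeta_2'(0;x)-\zeta_2'(0;x+1)} .
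$$
The last factors telescope. We have
$$
\frac{e^{-(1+c)t}}{(1-e^{-t})(1-e^{-dt})}=\frac{A_2}{t^2}+\frac{A_1}t+\Big(\gamma-\frac1{12}\Big)+O(t)
$$
for certain constants $A_1,A_2$. The Mellin representation of $\zeta_2$ then gives
$$
\zeta_2'(0;n+1+c)=A_2n^2\Big(\frac34-\frac{\log n}2\Big)+A_1n(\log n-1)-\Big(\gamma-\frac1{12}\Big)\log n+O(n^{-1}).
$$
Hence the constant term of $\sum_{j<\tau_0N}\log h_j$ is
\begin{equation}\label{small}
\zeta_2'(0;1+c)+\Big(\gamma-\frac1{12}\Big)\log\tau_0 .
\end{equation}
For $(Q_0,w_0)$ and small $\tau_0$, these norms are gamma integrals up to exponentially small relative errors. So \eqref{small} applies with $d=1$ and $c=0$. In that case $\gamma=0$ and $\zeta_2'(0;1)=\zeta'(-1)$.

\emph{Large degrees.} For either pair, use the variable $s=\log|z|^2$ and let primes denote $d/ds$. Put $\ell=\log Q''=\log\rho+s$ and $\tau=(j+\frac12)/N$. Then $h_j=\int e^{N(\tau s-Q)}we^{s/2}\,ds$. At the point where $Q'=\tau$, Laplace's method gives
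\begin{equation}\label{laplace}
\log h_j=N(\tau s-Q)+\frac12\log\frac{2\pi}N+f+\frac{e^{-\ell}}N\Big(\frac{f'^2}2-\frac{\ell'^2}{24}+\frac{f''}2+\frac{\ell''}8\Big)+O(N^{-2}).
\end{equation}
Sum over $\tau_0N\le j<N$ by the midpoint Euler--Maclaurin formula, using $d\tau=e^\ell ds$. The first term contributes the increment of $-s/24$ to the constant. For a radial function $v$ we have $|\partial v|^2dA=v'^2ds$. So the constant term of the sum is the integral of $\fa$ over the corresponding annulus, plus the increment across that annulus of
$$
\mathfrak b=\frac{f'}2+\frac{(\log\rho)'}8-\frac{\ell}{12}.
$$

\emph{Comparison.} For $(Q_1,w_1)$, the disc of mass $\tau_0$ has regularised action $\gamma\log(d\tau_0/\omega)$. On its boundary, $\mathfrak b=\frac c2-\frac{d-1}8-\frac1{12}\log(d\tau_0)$. Together with \eqref{small}, the full constant term is
$$
\LL_{\Int S}+\mathfrak b|_{\partial S}+\zeta_2'(0;1+c)+\gamma\log\frac\omega d+\frac{\log d}{12}+\frac{d-1}8-\frac c2 .
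$$
For $(Q_0,w_0)$ it is $\LL_{\Int S}+\mathfrak b|_{\partial S}+\zeta'(-1)$, with the same value of $\mathfrak b|_{\partial S}$. Subtracting and comparing with Theorem~\ref{T2} gives \eqref{kappa}.
\end{proof}

\section{Estimates for the one-point function}\label{S4}

\subsection{$\db$-estimates}
H\"ormander's theorem \cite{Ho,De} states the following. Let $\psi$ be subharmonic on $\C$, with $\Delta\psi\ge b>0$ near the support of $v$. Then $\db u=v$ has a solution with $\int|u|^2e^{-\psi}\le b^{-1}\int|v|^2e^{-\psi}$.

We call a subharmonic $\psi$ a \emph{barrier of strength $b$} for $(W,n)$ on an open set $D$ if
$$
W\le Ce^{-\psi}\ \text{on }\C,\qquad e^{-\psi}\le CW\ \text{ and }\ \Delta\psi\ge b\ \text{on }D,\qquad\liminf_{z\to\infty}|z|^{2n+2}e^{-\psi}>0 .
$$
For bounded $v$ with compact support in $D$, we then obtain $u$ with
\begin{equation}\label{dbar}
\db u=v,\qquad u=O(|z|^{n-1})\ \text{at }\infty,\qquad\|u\|^2\le C^2b^{-1}\|v\|^2 .
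\end{equation}
The growth bound follows from the Laurent expansion of $u$ at infinity.

\begin{lem}[\textbf{Barriers}]\label{Lbar}
Take $n=N$. The following barriers exist, with uniform constants.
\begin{itemize}
\item[(a)] The weights of Proposition~\ref{Pmeso} have barriers of strength $\lambda/(Cr^2)$ on $\D(0,4r)$, respectively near $\overline\Omega$.
\item[(b)] Let $L'\ge2L$ be large and put $s=L'\eps$. For large $N$, the weights of Proposition~\ref{Pmicro} have barriers of strength $L'^{2d}/(Cs^2)$ on $s<|z|<2s$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mu$ be a smooth probability measure supported in a fixed disc of $\Omega$ on which $\rho_t$ is bounded below. Let $K$ be a large constant. Put
$$
\psi=NV_t-\log\mathsf w-KU^\mu-\sum_{a_j\ne0}\min(c_j,0)\log|z-a_j|^2 .
$$
In (a), take $\mathsf w=|z|^{2c}(|z|/r)^{-2c\eta(z/r)}$, or $\mathsf w=1$ in the nonsingular case. In (b), take the same function with $s$ in place of $r$ if $c>0$, and take $\mathsf w=|z|^{2c}$ if $c\le0$.

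The negative part of $-\Delta\log\mathsf w$ is $O(r^{-2})$ and is supported in $r/2\le|z|\le r$, with $s$ in place of $r$ in (b). There it is dominated by $\frac12N\rho_t$. The term $K\mu$ is dominated in the same way, and the last sum contributes a subharmonic function. This gives the conditions on $\Delta\psi$. The remaining conditions follow from $V_t\le Q_t$, with equality on $S$, and from the polynomial growth of $w$.
\end{proof}

\subsection{Mesoscopic scales}
We use the Bergman kernel expansion on the sphere, for the bundle $\mathcal O(M)$ twisted by the canonical bundle. Its coefficients are in \cite{Lu,Wa}, and its uniformity is in \cite[Theorem 4.1.1]{MM}.

Let $\varphi-\log(1+|z|^2)$ be smooth on $\hC$, and let $(1+|z|^2)^2\Delta\varphi$ be positive on $\hC$. For $W=e^{-M\varphi}$, $n=M-1$ and $B=M\Delta\varphi$, the expansion reads
\begin{equation}\label{TYZ}
R=B+\frac12\Delta\log B+\frac16\Delta\Big(\frac{\Delta\log B}B\Big)+O\Big(\frac{M^{-2}}{(1+|z|^2)^2}\Big).
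\end{equation}
It is uniform over $C^\infty$-bounded families in which $(1+|z|^2)^2\Delta\varphi$ is bounded below.

The next lemma transfers \eqref{TYZ} to a disc. The weighted estimate in its proof follows Berndtsson and Charpentier \cite{BC}.

\begin{lem}[\textbf{Localisation}]\label{Lloc}
Let $\lambda$ be large, and let $(W,n)$ have a barrier of strength $\lambda/(Cr^2)$ on $\D(z_0,r)$. Suppose that on this disc $B=-\Delta\log W$ satisfies $B\ge\lambda/(Cr^2)$ and $|\nabla^kB|\le C_k\lambda r^{-2-k}$ for all $k$. Then \eqref{TYZ} holds at $z_0$, with error $O(r^{-2}\lambda^{-2})$.
\end{lem}

\begin{proof}
Rescale so that $z_0=0$ and $r=1$. Define $R^{\rm loc}$ by \eqref{ext}, using all holomorphic functions on $D=\D(0,1/2)$ and the norm over $D$. Clearly $R\le R^{\rm loc}$. Multiplying $W$ by the squared modulus of a zero-free holomorphic function does not change $R^{\rm loc}$. So $R^{\rm loc}$ depends only on $B|_D$.

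On $\D(0,\lambda^{-1/2})$, the function $\log W$ is harmonic up to $O(1)$. The mean value inequality gives
\begin{equation}\label{mean}
|u(0)|^2W(0)\le C\lambda\int_{\D(0,1/8)}|u|^2W\,dA
\end{equation}
for holomorphic $u$. In particular, $R^{\rm loc}(0)\le C\lambda$.

Let $F$ be extremal for $R^{\rm loc}(0)$, and put $v=\eta(2z)F$. Let $p$ be the orthogonal projection of $v$ onto the polynomials of degree less than $n$. Put $u=v-p$ and $\theta=\epsilon_0\sqrt\lambda\,\eta(4z)$, with $\epsilon_0$ a small constant.

In $L^2(We^{-\theta})$, the function $ue^\theta$ is orthogonal to these polynomials. So among the solutions of $\db U=\db(ue^\theta)$ with $U=O(|z|^{n-1})$, it has the least norm. The weight $We^{-\theta}$ has the barrier $\psi+\theta$. Hence \eqref{dbar} yields
$$
\int|u|^2e^\theta W\,dA\le\frac C\lambda\int|\db v+u\,\db\theta|^2e^\theta W\,dA .
$$
For small $\epsilon_0$, the term with $u\,\db\theta$ is absorbed on the left. Since $\theta=0$ where $\db v\ne0$, the left side is $O(\lambda^{-1})$. Now $u$ is holomorphic and $\theta=\epsilon_0\sqrt\lambda$ on $\D(0,1/8)$. So \eqref{mean} gives $|u(0)|^2W(0)\le Ce^{-\epsilon_0\sqrt\lambda}$. As $\|p\|\le1$ and $p(0)=F(0)-u(0)$, we conclude that
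$$
0\le R^{\rm loc}(0)-R(0)\le Ce^{-\epsilon_0\sqrt\lambda/3}.
$$

Finally, extend $B|_D$ to a positive density on $\hC$ of integer mass $M\asymp\lambda$, in such a way that $B/M$ stays in a bounded family as in \eqref{TYZ}. The corresponding weight $e^{-M\varphi}$ has the barrier $M\varphi$ and has the same $R^{\rm loc}$. The estimate just proved applies to it as well, and \eqref{TYZ} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pmeso}]
By Lemmas~\ref{Lreg} and \ref{Lbar}(a), Lemma~\ref{Lloc} applies at each point with $B=N\rho-\Delta\log w$. The ratio $\Delta\log w/(N\rho)$ is $O(\lambda^{-1})$, with the corresponding bounds on its derivatives. Expanding in this ratio gives \eqref{Rexp}.
\end{proof}

\subsection{Microscopic scale}
Scaling limits of this kind go back to \cite{AS,AKS}.

\begin{proof}[Proof of Proposition~\ref{Pmicro}]
Work in the variable $\zeta=z/\eps$, and write $\widehat W$ and $\widehat R$ for the rescaled weight and one-point function. The rescaled densities $N\eps^2\rho_t(\eps\zeta)$ converge in $L^p_{\rm loc}$ for some $p>1$. Their logarithmic potentials over any fixed disc therefore converge uniformly.

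It follows that on any fixed disc, after division by the squared modulus of a zero-free holomorphic function, $\widehat W$ equals $(1+o(1))W^\infty$ uniformly. The weight $W^\infty$ is comparable to $|\zeta|^{2tc}$ and is determined by $t$, $L$, the disc and the tangent cone. This has two consequences. First, for $u$ holomorphic on $\D(0,2L)$ and $|\zeta|\le L$,
\begin{equation}\label{mean2}
|u(\zeta)|^2\widehat W(\zeta)\le C_L|\zeta|^{2tc}\int_{\D(0,2L)}|u|^2\widehat W\,dA .
\end{equation}
This gives the asserted upper bound. Second, the local function $R^{\rm loc}_{L'}$ of the disc $\D(0,2L')$ converges as $N\to\infty$, and its limit depends only on $L'$ and the stated data.

Let $F$ be extremal for $R^{\rm loc}_{L'}(\zeta)$. Let $v$ be its product with a cutoff whose gradient is $O(1/L')$ and is supported in $L'<|\cdot|<2L'$. Define $p$ and $u=v-p$ as in the proof of Lemma~\ref{Lloc}. By Lemma~\ref{Lbar}(b) and \eqref{dbar}, we have $\|u\|^2\le CL'^{-2d}$. Then \eqref{mean2} gives
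$$
0\le\sqrt{R^{\rm loc}_{L'}(\zeta)}-\sqrt{\widehat R(\zeta)}\le C_L|\zeta|^{tc}L'^{-d}.
$$
Let $N\to\infty$ and then $L'\to\infty$.
\end{proof}

\section{Nonsingular potentials}\label{S5}

We prove Proposition~\ref{Psmooth} by induction on the number of boundary curves. The trial polynomials below are the leading terms of those of Hedenmalm and Wennman \cite{HW}. The $\db$-argument for their orthogonality is modelled on \cite{He}.

\subsection{Reduction to the sphere}
A \emph{spherical pair of mass} $m\in\mathbb N$ is a pair for which $Q-m\log(1+|z|^2)$ and $\log w+\log(1+|z|^2)$ are smooth on $\hC$. We call it \emph{regular} if there is a connected, closed, smoothly bounded set $S\subset\hC$ with the following properties. The form $\rho\,dA$ is positive on $S$, and $\sigma=1_S\rho\,dA$ has mass $m$. For $V=U^\sigma+\mathrm{const}$, the continuous function $Q-V$ on $\hC$ vanishes on $S$ and is positive elsewhere. We allow $S=\hC$.

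Let $I=-\frac12\int U^\sigma d\sigma+\int Q\,d\sigma$, and put
$$
\mathcal M_N=-IN^2+\frac{mN}2\log\frac{2\pi}N+N\int f\,d\sigma .
$$
We shall show that if $S$ has $b$ boundary curves, then for the weight $e^{-NQ}w$,
\begin{equation}\label{claim}
\sum_{j<mN}\log h_j=\mathcal M_N-\frac{2-b}{12}\log N+\mathrm{const}+O(N^{-1}).
\end{equation}
This statement is M\"obius invariant. Indeed, let $T(z)=(\alpha_1z+\alpha_2)/(\alpha_3z+\alpha_4)$ have determinant one. Replace $Q$ by $Q\circ T+m\log|\alpha_3z+\alpha_4|^2$, and $w$ by $(w\circ T)\,|\alpha_3z+\alpha_4|^{-2}$. This changes none of $Z_{mN}$, $I$ and $\int f\,d\sigma$.

\begin{lem}[\textbf{Changes outside the droplet}]\label{Lout}
Let $S\subset\C$ be compact and smoothly bounded, and let $V=U^\sigma+\mathrm{const}$, where $\sigma$ has support $S$ and mass $m$. For $i=0,1$, suppose that $Q_i$ and $\log w_i$ are smooth near $S$, that $Q_i=V$ and $\Delta Q_i>0$ on $S$, and that $w_0=w_1$ near $S$. Suppose also that $Q_i-V$ has a positive lower bound outside each neighbourhood of $S$, and that $e^{-N_0(Q_i-V)}w_i/(1+|z|^2)$ is integrable for some $N_0$. Then, with $W_i=e^{-NQ_i}w_i$,
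$$
\log Z_{mN}[W_1]-\log Z_{mN}[W_0]=O(N^{-k})\qquad\text{for every }k.
$$
\end{lem}

\begin{proof}
Let $\deg p<mN$, and let $p$ have unit norm for $W_0$ or $W_1$. The mean value inequality gives $|p|^2\le CNe^{NV}$ on $S$. Fix $z_0\in\Int S$ and apply the maximum principle to $\log|(z-z_0)p|^2-NV$ outside $S$. This gives $|p|^2\le CNe^{NV}/(1+|z|^2)$ on $\C$.

The same bound then holds for each weight $(1-t)W_0+tW_1$. Differentiating in $t$ bounds the difference of the free energies by
$$
CN\int|W_1-W_0|\,e^{NV}(1+|z|^2)^{-1}\,dA .
$$
Near $S$, the function $Q_1-Q_0$ vanishes to infinite order on $S$, while $Q_i-V\ge C^{-1}\operatorname{dist}(z,S)^2$. Away from $S$, the integral is exponentially small.
\end{proof}

By Lemma~\ref{Lout}, a nonsingular pair with a regular droplet may be altered away from $S$ into a regular spherical pair of mass one. Since $\chi=2-b$, Proposition~\ref{Psmooth} follows from \eqref{claim} and Stirling's formula for $N!$.

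The case $b=0$ of \eqref{claim} is known, cf.\ \cite{Kl14}, and we recall the argument. For $Q=m\log(1+|z|^2)$, $w=(1+|z|^2)^{-1}$ and $n=mN$, we have $h_j=j!\,(n-1-j)!/n!$. Hence
$$
\sum_{j<n}\log h_j=-\frac{n^2}2+\frac n2\log\frac{2\pi}n-\frac16\log n+\mathrm{const}+O(n^{-1}),
$$
which is \eqref{claim}. Join any other pair with $S=\hC$ to this one by a segment. Formula \eqref{TYZ} with $M=n+1$ gives \eqref{Rexp} on the whole sphere. The computation in Lemma~\ref{Lstep} then shows that $\sum\log h_j-\mathcal M_N$ changes by a constant plus $O(N^{-1})$.

\subsection{Filling a component of the complement}
Let $b\ge1$. Since $S$ is connected, each component $U$ of $\hC\setminus S$ is a Jordan domain. After a M\"obius map we may assume that $\C\setminus U$ lies in a very small disc about the origin. Put $m'=m+5$.

Choose a smooth foliation of $\overline U\setminus\{\infty\}$ by Jordan curves $\Gamma_\tau$, $m\le\tau<m'$, moving outwards with positive speed from $\Gamma_m=\partial U$. Require that $\Gamma_\tau=\{|z|^{-2}=m'-\tau\}$ for $\tau\ge m'-4$. Let $U_\tau$ be the exterior of $\Gamma_\tau$, and let $\phi_\tau$ be its conformal map onto the exterior of the unit disc, fixing $\infty$. Let $\nu_\tau$ be harmonic measure on $\Gamma_\tau$ seen from $\infty$. Define a smooth positive density on $U$ by
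$$
\widetilde\rho\,dA=\int_m^{m'}\nu_\tau\,d\tau .
$$
Then $\widetilde\rho=|z|^{-4}$ for $|z|\ge1/2$.

We can choose the foliation so that $\widetilde\rho-\rho$ vanishes to infinite order on $\Gamma_m$. To see this, write $\phi_m(\Gamma_\tau)=\{r(\tau,\theta)e^{i\theta}\}$. The equation $\widetilde\rho=\rho$ expresses $\partial_\tau r(\tau,\cdot)$ as a smooth positive functional of $r(\tau,\cdot)$. It therefore determines the Taylor series of $r$ at $\tau=m$ recursively. Borel's lemma realises this series. We then continue $r$, with $\partial_\tau r>0$, to the prescribed circles, which are also radial graphs in this coordinate.

Put $\mathcal G_\tau=\log|\phi_\tau|^2$ on $U_\tau$, and $\mathcal G_\tau=0$ elsewhere. Define
$$
\sigma_\tau=\sigma+\int_m^\tau\nu_s\,ds,\qquad V_\tau=V+\int_m^\tau\mathcal G_s\,ds=U^{\sigma_\tau}+F(\tau).
$$
The second identity defines $F(\tau)$. Let $\widetilde Q=V_{m'}$ on $U$ and $\widetilde Q=Q$ elsewhere. Near $\Gamma_m$, the function $\widetilde Q=V_{m'}$ has a smooth Laplacian, so it is smooth. We have $\widetilde Q\ge V_\tau$, with equality exactly on $S_\tau:=\operatorname{supp}\sigma_\tau$. Let $\widetilde w$ be smooth and positive, equal to $w$ near $\C\setminus U$ and to $|z|^{-2}$ for $|z|\ge1/2$.

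The pair $(\widetilde Q,\widetilde w)$ is regular of mass $m'$, and its droplet $S\cup U$ has $b-1$ boundary curves. By Lemma~\ref{Lout}, it may replace $(Q,w)$ on the left side of \eqref{claim}. We make this replacement and drop the tildes.

Let $I(\tau)$ and $\mathcal M_N(\tau)$ be defined as before, with $\sigma_\tau$ and $\tau$ in place of $\sigma$ and $m$. Then
\begin{equation}\label{flow}
I'(\tau)=F(\tau),\qquad F'(\tau)=\log|\phi_\tau'(\infty)|^2,\qquad\frac d{d\tau}\int f\,d\sigma_\tau=\int f\,d\nu_\tau .
\end{equation}

\begin{lem}[\textbf{Norms along the foliation}]\label{Lnorm}
There is a smooth function $C(\tau)$ such that, uniformly for $\tau=j/N\in[m,m'-1]$,
$$
\log h_j=\mathcal M_N(\tau+1/N)-\mathcal M_N(\tau)+C(\tau)/N+O(N^{-2}).
$$
\end{lem}

\begin{proof}
Write $\phi=\phi_\tau$. On $U_\tau$ we have $V_\tau=\tau\log|\phi|^2+2\re\mathcal Q$, with $\mathcal Q$ holomorphic also at $\infty$. Let $\mathsf b$ be holomorphic and zero-free on $U_\tau$, including $\infty$, with
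$$
|\mathsf b|^2w=\sqrt\rho\,|\phi'|\qquad\text{on }\Gamma_\tau .
$$
The functions $\phi,\mathcal Q,\mathsf b$ are smooth up to $\Gamma_\tau$ and smooth in $\tau$. Extend them smoothly to a thin collar inside $S_\tau$. Their $\db$-derivatives vanish to infinite order on $\Gamma_\tau$.

The function $Q-\tau\log|\phi|^2-2\re\mathcal Q$ vanishes on $\Gamma_\tau$ together with its gradient. Its Laplacian there is $\rho$, and it is positive in $U_\tau$. It thus equals $\mathsf t^2/2$, where $\mathsf t$ is smooth, positive in $U_\tau$, and satisfies $|\nabla\mathsf t|=2\sqrt\rho$ on $\Gamma_\tau$.

Let $\eta_1$ be a cutoff that equals $1$ near $\overline{U_\tau}$ and is supported in the union of $\overline{U_\tau}$ and the collar. Put $\Psi=\eta_1\phi^je^{N\mathcal Q}\mathsf b$. Then $|\Psi|^2W=\eta_1^2|\mathsf b|^2we^{-N\mathsf t^2/2}$. Laplace's method gives
\begin{equation}\label{Psi}
\|\Psi\|^2=\sqrt{2\pi/N}\,\big(1+C_1(\tau)/N+O(N^{-2})\big)
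\end{equation}
with $C_1$ smooth. At infinity $\Psi\sim Az^j$, and by \eqref{flow},
$$
\log|A|^2=NF(\tau)+\frac12F'(\tau)-\int f\,d\nu_\tau .
$$
The function $\db\Psi$ is supported in the collar, and its norm is $O(N^{-k})$ for every $k$. Apply \eqref{dbar} with the barrier $NV_\tau$ and $n=j$. We obtain a polynomial $p=Az^j+\cdots$ with $\|p-\Psi\|=O(N^{-k})$.

We claim that, whenever $\deg q<j$,
\begin{equation}\label{orth}
|\langle q,\Psi\rangle|\le CN^{-1}\|q\|\,\|\Psi\| .
\end{equation}
Put $v=q\phi^{-j}e^{-N\mathcal Q}/\mathsf b$. Then
$$
\langle q,\Psi\rangle=\int\eta_1v\,|\mathsf b|^2we^{-N\mathsf t^2/2}\,dA,\qquad\int_{\operatorname{supp}\eta_1}|v|^2|\mathsf b|^2we^{-N\mathsf t^2/2}\,dA\le\|q\|^2 .
$$
The function $v$ is holomorphic in $U_\tau$ and is $O(1/z)$ at infinity. In the collar, $|\db v|\le C_kN|\mathsf t|^k|v|$ for every $k$.

Let $\mathcal E(x)=\int_{-\infty}^xe^{-Ns^2/2}ds$. The function $\eta_1v\,(\partial\phi/\phi)\,\mathcal E(\mathsf t)$ is $O(z^{-2})$, so its $\db$-derivative has integral zero. For $\mathsf t<0$ we have $\mathcal E(\mathsf t)\le Ce^{-N\mathsf t^2/2}$. By the Cauchy--Schwarz inequality,
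$$
\int\eta_1v\,\frac{\partial\phi}\phi\,\db\mathsf t\;e^{-N\mathsf t^2/2}\,dA=O(N^{-k})\|q\| .
$$
On $\Gamma_\tau$ we have $(\partial\phi/\phi)\,\db\mathsf t=\sqrt\rho\,|\phi'|=|\mathsf b|^2w$. Therefore $|\mathsf b|^2w-(\partial\phi/\phi)\,\db\mathsf t=\mathsf t\,\mathsf a$ with $\mathsf a$ smooth.

It remains to bound $\int\eta_1v\,\mathsf a\,\mathsf t\,e^{-N\mathsf t^2/2}dA$. The region away from $\Gamma_\tau$ contributes an exponentially small multiple of $\|q\|$. Indeed, $\mathsf t^2$ is bounded below there and grows logarithmically, while $\mathsf a$ grows at most polynomially. Near $\Gamma_\tau$, write
$$
\mathsf t\,e^{-N\mathsf t^2/2}=-\frac{\db\big(e^{-N\mathsf t^2/2}\big)}{N\,\db\mathsf t}
$$
and integrate by parts. The Cauchy--Schwarz inequality then gives the bound $CN^{-5/4}\|q\|$. By \eqref{Psi}, this is \eqref{orth}.

By \eqref{orth}, removing from $p$ its projection onto the lower degrees changes $\|p\|^2$ by a factor $1+O(N^{-2})$. Thus $|A|^2h_j=\|\Psi\|^2(1+O(N^{-2}))$, that is,
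$$
\log h_j=-NF-\frac{F'}2+\frac12\log\frac{2\pi}N+\int f\,d\nu_\tau+\frac{C_1}N+O(N^{-2}).
$$
Taylor's formula and \eqref{flow} finish the proof.
\end{proof}

\begin{lem}[\textbf{The last $N$ norms}]\label{Lcap}
We have
$$
\sum_{j=(m'-1)N}^{m'N-1}\log h_j=\mathcal M_N(m')-\mathcal M_N(m'-1)-\frac1{12}\log N+\zeta'(-1)+O(N^{-1}).
$$
\end{lem}

\begin{proof}
For $|z|>1/2$ we have $f=0$ and $Q=m'\log|z|^2+|z|^{-2}+2\re H$, where $H$ is holomorphic also at $\infty$. Put $H_0=2\re H(\infty)$ and $j=m'N-1-k$, with $0\le k<N$.

Let $p$ be monic of degree $j$. Expand $pe^{-NH}$ in powers of $\zeta=1/z$. Orthogonality of these powers gives
$$
\|p\|^2\ge e^{-NH_0}\int_{|\zeta|<2}|\zeta|^{2k}e^{-N|\zeta|^2}dA(\zeta)=e^{-NH_0}\frac{k!}{N^{k+1}}\big(1+O(e^{-N/C})\big).
$$
For the matching upper bound, cut off $z^je^{N(H-H(\infty))}$ in the annulus $3/2<|\zeta|<2$. This annulus lies in $S_{j/N}$ and carries an exponentially small fraction of the norm. Correct the cut-off function by \eqref{dbar}, with the barrier $NV_{j/N}$ and $n=j$.

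The sum is therefore $-N^2H_0+\log\big(G(N+1)N^{-N(N+1)/2}\big)$, up to an exponentially small error. On the other hand, $F(m'-x)=H_0+x-x\log x$ for $0<x\le1$. So $I(m')-I(m'-1)=H_0+\frac34$. The lemma follows from
$$
\log\big(G(N+1)N^{-N(N+1)/2}\big)=-\frac34N^2+\frac N2\log\frac{2\pi}N-\frac{\log N}{12}+\zeta'(-1)+O(N^{-2}).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Psmooth}]
Sum Lemma~\ref{Lnorm} over $mN\le j<(m'-1)N$. The terms $C(\tau)/N$ form a Riemann sum. Together with Lemma~\ref{Lcap}, this gives
$$
\sum_{j=mN}^{m'N-1}\log h_j=\mathcal M_N(m')-\mathcal M_N(m)-\frac1{12}\log N+\mathrm{const}+O(N^{-1}).
$$
Subtract this from \eqref{claim} for the filled pair, which has $b-1$ boundary curves. The result is \eqref{claim} for $b$, and the induction is complete.
\end{proof}

\section{Singular curves}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\eps=N^{-1/(2d)}$, and put
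$$
Y_N(Q)=\log\frac{Z_N(Q,1)}{N!}+IN^2-\frac N2\log\frac{2\pi}N-N\int f\,d\sigma .
$$
Define $Q^r$ by \eqref{reg}, with $\eta(\operatorname{dist}(z,\Sigma)/r)$ in place of $\eta(z/r)$. Since $2d-2>-1$, the density lies in $L^p_{\rm loc}$ for some $p>1$. The proof of Lemma~\ref{Lreg} then applies around each point $p$ of $\Sigma$, uniformly, with limiting density $\omega(p)|\re\zeta|^{2d-2}$ in a suitable frame. The constant $\delta$ depends only on $d$.

\emph{Mesoscopic scales.} Lemma~\ref{Lloc} applies with the barrier $NV_t$, and gives \eqref{Rexp} within distance $2r$ of $\Sigma$. In the proof of Lemma~\ref{Lstep} the support now has area $O(r)$, and $\fa=O(r^{-2})$ on it. So one dyadic step changes $Y_N$ by $O(1/r)$. By Proposition~\ref{Psmooth}, $Y_N(Q^{r_*})=O(\log N)$. Summing the steps gives
\begin{equation}\label{c1}
\limsup_{N\to\infty}\eps\,|Y_N(Q^{L\eps})|\le C/L .
\end{equation}

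\emph{Microscopic scale.} Consider the segment from $Q^{L\eps}$ to $Q$. Along it, $N(Q_t-Q^{L\eps})$ is bounded by a constant depending on $L$. So $N$ times the obstacle function of $Q^{L\eps}$ is a barrier for every weight on the segment. On $\D(p,2L'\eps)$, its strength is at least $C_L^{-1}\eps^{-2}\min(1,L'^{2d-2})$.

Repeat the proof of Proposition~\ref{Pmicro} around $p$, with $c=0$. It now gives $\|u\|^2\le C_L(L'^{-2}+L'^{-2d})$, which still tends to zero as $L'\to\infty$. Hence the rescaled one-point function at $p$ is bounded, and it converges to a limit determined by $d,L,t$ and $\omega(p)$. Evaluate the three terms in \eqref{last} in normal coordinates along $\Sigma$. Dominated convergence gives
\begin{equation}\label{c2}
\eps\big(Y_N(Q)-Y_N(Q^{L\eps})\big)\longrightarrow\int_\Sigma J_L(\omega(p))\,|dp|
\end{equation}
for a function $J_L$ that depends only on $d$ and $L$. By \eqref{c1}, the sequence $\eps Y_N(Q)$ converges, and its limit differs from the right side of \eqref{c2} by $O(1/L)$.

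\emph{Reference.} Take $Q$ radial, with $\Sigma$ the unit circle. Let $\rho=\omega\,||z|-1|^{2d-2}$ near $\Sigma$, with $\omega$ constant, and let $\rho$ be constant near the origin. In the notation of Section~\ref{Sref}, put $h(\xi)=\int e^{\xi s+s/2-NQ}ds$, so that $h_j=h(j+\frac12)$.

The degrees $j<\tau_0N$ contribute $O(\log N)$ to $Y_N$, by the Ginibre formula. The function $\log h$ is convex, with bounded derivative on $[\tau_0N,N]$. So the remaining sum equals the corresponding integral up to $O(1)$. Thus
$$
Y_N(Q)=\int_{\tau_0N}^N\Big(\log h(\xi)-(\xi s-NQ)-\frac12\log\frac{2\pi}N-f\Big)\Big|_{NQ'(s)=\xi}\,d\xi+O(\log N).
$$
Put $\lambda=N|s|^{2d}$. By Laplace's method, the integrand is $O(1/\lambda)$ for $\lambda\ge1$. For $\lambda\le1$ it is $O(1+|\log\lambda|)$.

Substitute $s=2(4N\omega)^{-1/(2d)}x$. Then $NQ$, minus its tangent at $s=0$, tends to $P(x)$, and $d\xi$ becomes $\frac12(4N\omega)^{1/(2d)}P''(x)(1+o(1))\,dx$. By dominated convergence,
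$$
\eps Y_N(Q)\longrightarrow2\pi\,b_d\,(4\omega)^{1/(2d)} .
$$
Comparing with \eqref{c1} and \eqref{c2}, we find $J_L(\omega)=b_d(4\omega)^{1/(2d)}+O(1/L)$, locally uniformly in $\omega>0$. Insert this into \eqref{c2} for a general curve, and let $L\to\infty$.
\end{proof}

\end{document}
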